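\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

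\begin{document}

\title{Denominators of rational points on conic bundle surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Almost all integers and almost all primes that pass the obvious congruence test are expected to be sums of three cubes. This is known only under strong hypotheses. We prove the corresponding statements unconditionally for every smooth form of bidegree $(2,2)$, that is, with $\PP^1\times\PP^1$ in place of $\PP^2$. We also obtain a local--global principle for almost all denominators of rational points on cubic surfaces with two skew lines. Finally, we show that $n^3$ is a sum of three positive cubes without a common factor for almost all integers $n$, and for almost all primes $n$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The integral Hasse principle}
The complement of a smooth anticanonical curve in a del Pezzo surface is a borderline case for integral points. Away from special curves, their number is expected to grow only like a power of the logarithm of the height; see \cite{BW} for cubic surfaces. The Hasse principle can fail for an individual surface. A natural problem is therefore to fix an equation $F$ for the curve, and to decide whether $F=n$ is soluble in integers for almost all $n$ for which it is locally soluble. Here and below, a property holds for \emph{almost all} members of a set of positive integers if the exceptions have natural density zero. For a set of primes, we require density zero relative to all primes.

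The best known case is $F=x^3+y^3+z^3$ on $\PP^2$. Wang has shown that almost all integers \cite{Wan21} and almost all primes \cite{Wan23} not congruent to $\pm4$ modulo $9$ are represented, assuming conjectures on $L$-functions or on the zeros of a cubic form in six variables. The main unconditional result of this kind is due to Ghosh and Sarnak \cite{GS22}. It treats almost all integers for the Markoff polynomial $x^2+y^2+z^2-xyz$, where the curve at infinity is a triangle of lines. In this paper the curve at infinity is smooth.

\subsection{Biquadratic forms}
Write $\ba=(s,t)$ and $\bu=(u,v)$. We call a form $F(\ba;\bu)$ of bidegree $(2,2)$ \emph{smooth} if it defines a smooth curve in $\PP^1\times\PP^1$. Equivalently, its discriminant with respect to $\bu$ is a separable binary quartic form in $\ba$. Our first result solves the problem for all such forms.

\begin{theorem}\label{thm:biquadratic}
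Let $F$ be a smooth integral form of bidegree $(2,2)$ which takes a positive value. Call $n\geq1$ admissible if $F(\ba;\bu)=n$ is soluble in $\Z_\ell$ for every prime $\ell$. Then almost all admissible integers, and almost all admissible primes, are values of $F$ on $\Z^4$.
\end{theorem}

One may also impose congruence conditions and real conditions on the solution (Theorem \ref{thm:precise}). The form is allowed to be positive definite. In that case only about $X\log X$ integer points satisfy $0<F\leq X$, so that no power of $X$ can be lost in the argument.

\subsection{Cubic surfaces}
For a cubic surface, the problem asks which integers occur as denominators of rational points.

\begin{theorem}\label{thm:cubic}
Let $Y\subset\PP^3_\Q$ be a smooth cubic surface $C(x_0,\ldots,x_3)=0$ which contains two skew lines defined over $\Q$, and whose section $x_0=0$ is smooth. Fix a non-empty open set $V\subset Y(\R)$ and a residue class $\mathbf{b}\bmod m$ in $\Z^4$. Call $n\geq1$ admissible if
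\begin{equation}\label{eq:cubic}
C(\bx)=0,\qquad x_0=n,\qquad \bx\equiv\mathbf{b}\bmod m
\end{equation}
has a primitive solution in $\Z_\ell^4$ for every prime $\ell$. Then for almost all admissible integers $n$, and almost all admissible primes $n$, it has a primitive solution in $\Z^4$ which represents a point of $V$.
\end{theorem}

The Fermat cubic surface has no pair of skew rational lines, but we are able to treat it as well.

\begin{theorem}\label{thm:fermat}
Let $V$ be a non-empty open subset of the real surface $y_1^3+y_2^3+y_3^3=1$. For almost all positive integers $n$, and for almost all primes $n$, there are integers $x_1,x_2,x_3$ with
\[
x_1^3+x_2^3+x_3^3=n^3,\qquad \gcd(x_1,x_2,x_3)=1,\qquad n^{-1}(x_1,x_2,x_3)\in V.
\]
In particular, the cube of almost every prime is a sum of three positive cubes.
\end{theorem}

For comparison, the sums of three positive cubes have upper density at most $\Gamma(4/3)^3/6<0.12$ among all integers (see \cite[\S1]{Wan21}). Lower bounds of the expected order are known for the total number of rational points of bounded height on these surfaces. They are due to Slater and Swinnerton-Dyer \cite{SSD98} when there are two skew lines, and to Frei, Loughran and Sofos \cite{FLS18} for a class that includes the Fermat cubic. Such bounds do not show how the points are shared among the denominators, and we know of no earlier result giving almost all of them.

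\subsection{Conic bundles}
On each fibre of a conic bundle that has a rational point, the function $F$ becomes a binary quadratic form. A fibre of height $T$ contributes about $T^{-2}$ representations on average, and the sum of these contributions only just diverges. Summing densities over fibres of small height is the technique of \cite{FLS18}. Second moments over a family of binary quadratic forms were used by Bourgain and Fuchs \cite{BF11} and in \cite{GS22}.

What we need is that different fibres are almost independent. We show by class field theory that two of our forms are correlated only through their genera (Proposition \ref{prop:correlation}). This reduces the second moment to a study of common factors of values of a binary quartic form, together with a convergent Euler product. The reduction is the same for primes as for integers, and for primes it involves only finitely many fibres at a time.

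The argument gives no rate of decay for the exceptional set. It also does not apply to ternary cubic forms, since $\PP^2$ has no conic bundle.

\subsection{Plan of the paper}
In \S\ref{sec:forms} we estimate the first two moments of representation functions of binary quadratic forms. In \S\ref{sec:fibres} we choose the fibres and study their discriminants. These are combined in \S\ref{sec:sum}, where we prove a more precise version of Theorem \ref{thm:biquadratic}. Theorems \ref{thm:cubic} and \ref{thm:fermat} are proved in \S\ref{sec:cubic}.

\section{Values of binary quadratic forms}\label{sec:forms}

\begin{notation}
The letter $\ell$ always denotes a prime, and sums and products over primes are taken in increasing order. We write $\tau$ for the divisor function and $\varphi$ for Euler's function. Fix a large number $z$ and put
\[
M=\prod_{\ell\leq z}\ell,\qquad \Z_M=\prod_{\ell\leq z}\Z_\ell.
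\]
Fix also an integer $N$ with the same prime factors as $M$, and $n_0\in\Z_M^\times$. Implied constants may depend on all fixed data, including $z$. We write $O^*$ when the constant depends at most on the forms $\Delta$ and $R$ of \S\ref{sec:fibres}.

We treat two cases together. In the \emph{prime case}, $\cA$ is the set of primes exceeding $z$. In the \emph{integer case}, $\cA$ is the set of squarefree positive integers coprime to $M$. We write $\av{g}$ for the average of a function $g$ over $\cA\cap[1,X]$.
\end{notation}

We shall use the elementary fact that a sublattice of $\Z^2$ of index $d$ contains
\begin{equation}\label{eq:lattice}
O(1+B^2/d)
\end{equation}
vectors of length at most $B$ whose coordinates have bounded greatest common divisor. Indeed, either these vectors are collinear, or the disc of radius $B$ contains two independent vectors of the lattice.

\subsection{Representation functions}

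\begin{definition}\label{def:marked}
A \emph{marked form of size $T$}, where $T$ is large, is a tuple $(q,\Omega,w,e)$ with the following properties.
\begin{enumerate}
\item The binary quadratic form $q$ has coefficients $O(T^2)$, with denominators dividing a fixed power of $M$. Its discriminant is $cD$, where $c$ is a fixed unit of $\Z[1/M]$ and $D\asymp T^4$ is a squarefree positive integer coprime to $M$.
\item The set $\Omega\subset\Z_M^2$ is a residue class to a fixed modulus, and $q$ maps the uniform distribution on $\Omega$ to the uniform distribution on $n_0+N\Z_M$.
\item The function $w\geq0$ on $\R^2\smallsetminus\{0\}$ is smooth and invariant under positive scalars. On the unit circle it has integral $\gg1$, its derivatives of each order $k\geq0$ are $O_k(1)$, and $q\gg T^2$ on its support.
\item The positive integer $e\ll T^{O(1)}$ is a multiple of $D$.
\end{enumerate}
\end{definition}

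For a marked form and a positive integer $n$ coprime to $eM$, let
\[
r(n)=\sum_{\substack{\bu\in\Z^2\cap\Omega\\ q(\bu)=n}}w(\bu).
\]
Put $r(n)=0$ for all other $n$. Let $K=\Q(\sqrt{cD})$, let $\chi$ be its quadratic character, and for $\ell>z$ define
\[
h(\ell)=\begin{cases}\chi(\ell)&\text{if }\ell\nmid e,\\ -1&\text{if }\ell\mid e.\end{cases}
\]
All asymptotic statements in this section are for $X\to\infty$. In the prime case the marked forms are fixed. In the integer case the statements are uniform for sizes $\log X\leq T\leq(\log X)^{O(1)}$.

For a number field $k$, let $G_k=\mathbb{A}_k^\times/k^\times\R_{>0}$. This is a compact group, which we give its Haar probability measure, and $G_\Q=\widehat\Z^\times$. Identify $\Q^2$ with $K$ in such a way that $q$ is a rational multiple of the norm. For $\ell>z$ put
\[
\Omega_\ell=\{\bu\in\Z_\ell^2:q(\bu)\in\Z_\ell^\times\}.
\]
As $D$ is squarefree, we have $\Z_\ell^2=y_\ell\OO_\ell$ and $\Omega_\ell=y_\ell\OO_\ell^\times$ for some $y_\ell$, where $\OO_\ell=\OO_K\otimes\Z_\ell$. Let $W$ be the function on $\mathbb{A}_K^\times$ given by $w$ times the indicator function of $\Omega\times\prod_{\ell>z}\Omega_\ell$, and set
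\[
\phi(y)=\sum_{\xi\in K^\times}W(\xi y),\qquad \delta=\int_{G_K}\phi.
\]
The function $\phi$ on $G_K$ is invariant under $\OO_\ell^\times$ for all $\ell>z$. A solution $\bu$ of $q(\bu)=n$ determines an integral ideal of norm $n$, generated at $\ell>z$ by $\bu/y_\ell$. Hence for $\gcd(n,eM)=1$ we have
\begin{equation}\label{eq:ideals}
r(n)=\sum_{\Nm\mathfrak n=n}\phi([\mathfrak n]),
\end{equation}
where $[\mathfrak n]$ is the inverse of an id\`ele that generates $\mathfrak n$ and is trivial away from $n$.

We claim that
\begin{equation}\label{eq:phi}
\phi\ll1\qquad\text{and}\qquad \delta\gg\frac1{T^2L(1,\chi)}.
\end{equation}
If $\xi y$ and $\xi'y$ lie in the support of $W$, then the trace and norm of $\xi/\xi'$ are bounded at every place and integral at every $\ell>z$. This leaves $O(1)$ possibilities, and proves the first bound. For the second, use the measure on $\mathbb{A}_K^\times$ with local factors $d\bu/|q(\bu)|$ and convergence factors $\lambda_\ell=(1-1/\ell)^{-1}(1-\chi(\ell)/\ell)^{-1}$. By the class number formula, the group of id\`ele classes of norm one has volume $L(1,\chi)$. Since $\lambda_\ell\operatorname{vol}(\Omega_\ell)=1$ for $\ell>z$, unfolding gives
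\[
\delta=\frac{\operatorname{vol}(\Omega)\prod_{\ell\leq z}\lambda_\ell}{L(1,\chi)}\int_{0<q(\bu)\leq1}w(\bu)\,d\bu,
\]
and the integral is $\gg T^{-2}$.

\begin{lemma}\label{lem:mean}
We have $\av r\sim\kappa\delta$, where $\kappa=1$ in the prime case, and in the integer case
\[
\kappa=\prod_{\ell>z}\left(1+\frac{h(\ell)}{\ell+1}\right).
\]
\end{lemma}

\begin{proof}
In the prime case this follows from \eqref{eq:ideals} and Hecke's theorem that the prime ideals of a number field $k$ are equidistributed in $G_k$ \cite[Ch.~XV]{Lan94}.

In the integer case, expand $\phi$ in characters $\psi$ of $G_K$. It is invariant under the unit id\`eles congruent to $1$ modulo a fixed power of $M$. It is thus a function on $T^{O(1)}$ circles of length $T^{O(1)}$, with bounded derivatives of each order. So for any fixed $A$ we have $\sum_\psi|\widehat\phi(\psi)|\mathfrak c(\psi)^A\ll T^{O(1)}$, where $\mathfrak c(\psi)$ is the analytic conductor. The series
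\[
\sum_{\substack{n\in\cA\\ \gcd(n,e)=1}}n^{-\sigma}\sum_{\Nm\mathfrak n=n}\psi([\mathfrak n])
\]
is a Hecke $L$-function times an Euler product which is holomorphic and $\ll T^{O(1)}$ for $\Re\sigma\geq3/4$. It has a pole there only when $\psi=1$. Perron's formula and the convexity bound \cite[Ch.~5]{IK04} now give
\[
\av r=\kappa\delta+O(T^{O(1)}X^{-\eta})
\]
for an absolute constant $\eta>0$. Here $\kappa$ is the mean over $\cA$ of $\prod_{\ell\mid n}(1+h(\ell))$, which is the stated product. Comparing it with $L(1,\chi)$ and using \eqref{eq:phi}, we obtain
\begin{equation}\label{eq:kappa}
\kappa\delta\gg T^{-2}\exp\Bigl(-2\sum_{\ell\mid e,\ \ell>z}\frac1\ell\Bigr)\gg T^{-3}.
\end{equation}
The error term is therefore negligible.
\end{proof}

\subsection{Correlations}
We now consider two marked forms, whose data we distinguish by subscripts.

\begin{proposition}\label{prop:correlation}
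If $D_1\neq D_2$ then
\[
\frac{\av{r_1r_2}}{\av{r_1}\av{r_2}}\leq\varphi(N)\,\tau(\gcd(D_1,D_2))\,\Theta+o(1),
\]
where $\Theta=1$ in the prime case, and in the integer case
\[
\Theta=\exp\Bigl(\sum_{\ell>z}\frac{h_1(\ell)h_2(\ell)}\ell+O^*(1/z)\Bigr).
\]
\end{proposition}

\begin{proof}
By symmetry we may assume that some prime $\ell_0$ divides $D_2$ but not $D_1$. Then $L=K_1K_2$ is biquadratic, and $L/K_1$ is ramified above $\ell_0$. Put $\Psi=(\phi_1\circ\Nm_{L/K_1})(\phi_2\circ\Nm_{L/K_2})$. For $n\in\cA$ coprime to $e_1e_2$, taking relative norms is a bijection from ideals of $L$ of norm $n$ to pairs of ideals of $K_1$ and $K_2$ of norm $n$. Hence
\[
r_1(n)r_2(n)=\sum_{\Nm\mathfrak N=n}\Psi([\mathfrak N]).
\]
The proof of Lemma \ref{lem:mean}, applied to $L$, shows that $\av{r_1r_2}$ equals $\kappa_{12}\int_{G_L}\Psi$ up to an error $o(\av{r_1}\av{r_2})$. Here $\kappa_{12}=1$ in the prime case, and otherwise
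\[
\kappa_{12}=\prod_{\ell>z}\left(1+\frac{h_1(\ell)+h_2(\ell)+h_1(\ell)h_2(\ell)}{\ell+1}\right).
\]
Thus $\Theta=\kappa_{12}/(\kappa_1\kappa_2)$ has the stated shape, and it remains to bound the integral.

Expand $\phi_1$ and $\phi_2$ in characters. Only characters unramified outside $M$ occur. A pair $(\psi_1,\psi_2)$ contributes to the integral only if
\[
\psi_1\circ\Nm_{L/K_1}=\psi_2^{-1}\circ\Nm_{L/K_2}.
\]
The right-hand side is fixed by the generator of $\operatorname{Gal}(L/K_2)$, which restricts to the non-trivial automorphism $\iota$ of $K_1$. So $\psi_1^\iota/\psi_1$ is trivial on norms from $L$. It is therefore either trivial or the character of $L/K_1$, and the latter is excluded by ramification at $\ell_0$. By Hilbert's Theorem 90 for id\`ele classes, $\psi_1=\vartheta\circ\Nm_{K_1/\Q}$ for a character $\vartheta$ of $G_\Q$. Then $\psi_2\cdot(\vartheta\circ\Nm_{K_2/\Q})$ is trivial on norms from $L$, so it is $1$ or $\chi_1\circ\Nm_{K_2/\Q}$. Hence $\psi_2$ also factors through the norm to $\Q$.

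We may therefore replace each $\phi_i$ by its average over the kernel of the norm $G_{K_i}\to G_\Q$. Unfolding shows that the norm maps the measure $\phi_i(y)\,dy$ to $\delta_i$ times the distribution of $q_i$ on $\Omega_i\times\prod_{\ell>z}\Omega_{i,\ell}$. The density of this distribution on $\widehat\Z^\times$ is
\[
f_i(x)=\varphi(N)\,\mathbf 1_{x\equiv n_0\bmod N}\prod_{\ell\mid D_i}\left(1+\epsilon_{i,\ell}\left(\frac x\ell\right)\right)
\]
for certain signs $\epsilon_{i,\ell}$. The norm groups of $K_i$ and $L$ have index $2$ and $4$ in $G_\Q$. So the average of $\phi_i$ is $\frac12\delta_if_i\circ\Nm_{K_i/\Q}$, and
\[
\int_{G_L}\Psi=\delta_1\delta_2\int_{\widehat\Z^\times}f_1f_2\leq\delta_1\delta_2\,\varphi(N)\,\tau(\gcd(D_1,D_2)).\qedhere
\]
\end{proof}

\subsection{The diagonal}

\begin{lemma}\label{lem:diagonal}
We have $\av{r^2}\ll T^2\Lambda\av r^2$ for large $X$, where $\Lambda=L(1,\chi)$ in the prime case and $\Lambda=\exp(4\sum_{\ell\mid e,\ \ell>z}1/\ell)$ in the integer case.
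\end{lemma}

\begin{proof}
In the prime case $r\ll1$ on $\cA$ by \eqref{eq:ideals} and \eqref{eq:phi}, and the result follows from Lemma \ref{lem:mean}.

In the integer case it suffices, by \eqref{eq:kappa}, to show that $q(\bu)=q(\bu')$ has $O(U^2)$ integer solutions with $|\bu|,|\bu'|\ll U=\sqrt X/T$. We may discard those with $\bu'=\pm\bu$. Let $H$ be a fixed multiple of the matrix of $q$ that has integer entries. Its content is bounded, and $|H\bd|\asymp T^2|\bd|$ for all $\bd$. The vectors $\bu-\bu'$ and $\bu+\bu'$ are non-zero multiples of primitive vectors $\bd$ and $\bd^*$ which are orthogonal for $H$. The number of remaining solutions is thus
\[
\ll U^2\sum_{|\bd|\ll U}\frac1{|\bd||\bd^*|}.
\]
Let $g$ be the greatest common divisor of the coordinates of $H\bd$. Then $g\mid\det H$ and $|\bd^*|\asymp T^2|\bd|/g$, and $\bd$ lies in a lattice of index $\gg g$ that depends only on $g$. By \eqref{eq:lattice}, all but $O(1)$ of the terms with a given $g$ contribute $O(T^{-2}\log X)$ in total.

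This leaves $O(\tau(|\det H|))$ terms. Two different unordered pairs of orthogonal lines determine $H$ up to a scalar, so they satisfy $|\bd_1||\bd_1^*|\cdot|\bd_2||\bd_2^*|\gg T^2$. Hence all but $O(1)$ of these terms are $O(1/T)$. Since $T\geq\log X$, the whole sum is $O(1)$.
\end{proof}

\section{Families of fibres}\label{sec:fibres}

\subsection{The parameter sets}
Fix a separable binary quartic form $\Delta\in\Q[s,t]$ and a non-zero form $R\in\Z[s,t]$. We take $z$ so large that, for $\ell>z$, the form $\Delta$ is integral and separable modulo $\ell$, and $R$ is non-zero modulo $\ell$. Let $\cB\subset\R^2$ be a closed box with non-empty interior on which $\Delta R\neq0$. We require it to be disjoint from its images under the finitely many non-trivial linear automorphisms of $\Delta$. A small box about a general point has these properties. Put
\[
\cT(T)=\{\ba\in\mathcal N^2\cap T\cB:\ba\equiv\ba_0\bmod M^k\},
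\]
where the residue class is one on which $|\Delta|_\ell$ is a non-zero constant for each $\ell\leq z$. We allow two choices of $\mathcal N$.
\begin{enumerate}
\item[(I)] $\mathcal N=\Z$.
\item[(II)] $\mathcal N$ is the set of positive integers all of whose prime factors are $1$ modulo $3$. In this case we assume that $\ba_0=(1,1)$, that $\cB\subset\R_{>0}^2$, and that $\Delta$ is reducible over $\Q$.
\end{enumerate}
For $\ell>z$ let $\pi_\ell$ be the uniform probability measure on $\Z_\ell^2$, except that in case (II) with $\ell\equiv2\bmod3$ we take the uniform measure on $(\Z_\ell^\times)^2$. Let $\pi=\prod_{\ell>z}\pi_\ell$. As $T\to\infty$, the following hold.
\begin{enumerate}
\item[(a)] $\#\cT(T)\asymp T^2$ in case (I), and $\#\cT(T)\asymp T^2/\log T$ in case (II).
\item[(b)] $\cT(T)$ becomes equidistributed in $\prod_{\ell>z}\Z_\ell^2$ with respect to $\pi$.
\item[(c)] If $d\leq T^{1/2}$ is coprime to $M$, then the proportion of $\cT(T)$ in any residue class modulo $d$ is at most a constant times the $\pi$-measure of that class.
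\end{enumerate}
In case (I) these are clear. In case (II), parts (a) and (b) follow from the Landau--Selberg--Delange method \cite[Ch.~II.5]{Ten15}. It shows that $\mathcal N$ has $\sim c_1x/\sqrt{\log x}$ elements up to $x$, and that the sum of a Dirichlet character over these elements is of smaller order unless its conductor divides $3$. Part (c) is the upper bound sieve \cite[Thm.~2.2]{HR74}, applied to the primes $\ell\equiv2\bmod3$ in each coordinate.

\subsection{Discriminants}
Let $D(\ba)$ be the part of $|\Delta(\ba)|$ composed of primes exceeding $z$. It is a constant multiple of $\Delta(\ba)$ on our sets. In what follows, $o(1)$ refers to $T\to\infty$ with $T'\geq T$.

\begin{lemma}\label{lem:family}
There are subsets $\cT^*(T)\subset\cT(T)$, of relative size $1-O^*(1/z)-o(1)$, on which the values $D(\ba)$ are squarefree and distinct. Moreover, the average over $\cT^*(T)\times\cT^*(T')$ satisfies
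\[
\E\,\tau\bigl(\gcd(D(\ba),D(\ba'))\bigr)^2\leq1+O^*(z^{-1/2})+o(1).
\]
\end{lemma}

\begin{proof}
The condition $\ell^2\mid\Delta(\ba)$ has $\pi_\ell$-measure $O^*(\ell^{-2})$. By (b), (c) and dominated convergence, it holds for some $z<\ell\leq T^{1/4}$ on a proportion $O^*(1/z)+o(1)$ of $\cT(T)$. Remove these vectors, and also the $O(T^{7/4})$ vectors divisible by a prime exceeding $T^{1/4}$. The remaining vectors have bounded greatest common divisor. For each $\ell>T^{1/4}$, those with $\ell^2\mid\Delta(\ba)$ lie in at most four lattices of index $\ell^2$. Here $\ell\ll T^2$, and $\ell\ll T^{3/2}$ when $\Delta$ is reducible. Summing \eqref{eq:lattice} over these primes gives $O(T^2/\log T)$ in case (I) and $O(T^{7/4})$ in case (II). Both are negligible by (a).

The quartic surface $\Delta(\ba)=\Delta(\ba')$ is smooth. By Heath-Brown \cite{HB02}, it has $O(T^{2-\eta})$ integer points of size $O(T)$ outside its lines, for some $\eta>0$. Lines not defined over $\Q$ contribute $O(T)$. A rational line on which $\Delta$ does not vanish identically is the graph of an automorphism of $\Delta$. By the choice of $\cB$, we can therefore make the values $D(\ba)$ distinct by removing $O(T^{2-\eta}+T)$ further vectors. This defines $\cT^*(T)$.

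Let $\nu_T(d)$ be the proportion of $\cT^*(T)$ on which $d\mid D(\ba)$, and let $\omega(d)$ be the number of prime factors of $d$. The required average is
\[
1+\sum_{d>z}3^{\omega(d)}\nu_T(d)\nu_{T'}(d),
\]
so by Cauchy--Schwarz we may assume that $T=T'$. For squarefree $d$, the condition $d\mid\Delta(\ba)$ has $\pi$-measure $O^*(d^{-9/10})$. By (b), (c) and dominated convergence, the terms $d\leq T^{1/2}$ contribute $O^*(z^{-1/2})+o(1)$. For larger $d$, \eqref{eq:lattice} gives $\nu_T(d)\ll T^{-1/3}$, while $\sum_d3^{\omega(d)}\nu_T(d)\ll T^{1/6}$ by the divisor bound. These terms contribute $o(1)$.
\end{proof}

\subsection{Euler products}

\begin{lemma}\label{lem:exp}
For $\ell>z$ let $\xi_\ell$ be a function of $(\ba,\ba')\bmod\ell$ with values in $[-4,4]$, whose mean with respect to $\pi_\ell\times\pi_\ell$ is $O^*(\ell^{-1/2})$. Suppose that $\log T\leq y\leq(\log T)^{O(1)}$. Then the average over $\cT^*(T)\times\cT^*(T')$ satisfies
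\[
\E\exp\Bigl(\sum_{z<\ell\leq y}\frac{\xi_\ell}\ell\Bigr)\leq1+O^*(z^{-1/2})+o(1).
\]
\end{lemma}

\begin{proof}
By positivity and Lemma \ref{lem:family}, we may average over $\cT(T)\times\cT(T')$ instead. Let $S$ be the sum in the exponent, and put $y_1=\sqrt{\log T}$. The primes in $(y_1,y]$ contribute $O(1)$ to $S$, and the product of the primes up to $y_1$ is less than $T^{1/2}$. Hence (c) gives $\E\exp(2S)\ll1$.

If $I$ is a set of primes exceeding $z$ with product at most $T^{1/2}$, then (c) also gives
\[
\Bigl(\E\Bigl|\sum_{\ell\in I}\frac{\xi_\ell}\ell\Bigr|^2\Bigr)^{1/2}\ll\Bigl(\sum_{\ell\in I}\ell^{-2}\Bigr)^{1/2}+\sum_{\ell\in I}\ell^{-3/2}.
\]
Apply this to the primes in $(z',y_1]$, for a fixed $z'>z$, and to consecutive blocks of $b=\lfloor\sqrt{y_1}\rfloor$ primes covering $(y_1,y]$. A block with least prime $\ell$ contributes at most $\sqrt b/\ell$ to the first term, and these quantities sum to $O(b^{-1/2})$. So the part of $S$ with $\ell>z'$ has root mean square $O(z'^{-1/2})+o(1)$.

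Together with (b), this shows that $S$ converges in distribution to $\sum_{\ell>z}\xi_\ell/\ell$ under $\pi\times\pi$. By uniform integrability, $\E\exp(S)$ tends to $\prod_{\ell>z}(1+O^*(\ell^{-3/2}))$.
\end{proof}

Suppose now that to each $\ba\in\cT^*(T)$, for all large $T$, we attach a marked form of size $T$ with
\begin{equation}\label{eq:attached}
K=\Q\bigl(\sqrt{\Delta(\ba)}\bigr),\qquad D=D(\ba),\qquad e=D(\ba)|R(\ba)|.
\end{equation}

\begin{lemma}\label{lem:euler}
The average of $\Lambda$ over $\cT^*(T)$ is $O(1)$. Let $J$ be fixed and $T\leq T'\leq T^J$. Then the average over $\cT^*(T)\times\cT^*(T')$, with the terms $D(\ba)=D(\ba')$ omitted, satisfies
\[
\E\,\Theta^2\leq1+O^*(z^{-1/2})+o(1).
\]
\end{lemma}

\begin{proof}
We use the following consequence of \cite[Prop.~2.2]{GrS03}. There is a constant $A\geq2$ such that, for all but $O(Q^{1/9})$ primitive quadratic characters $\psi$ of conductor at most $Q$,
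\begin{equation}\label{eq:short}
\sum_{\ell>(\log Q)^A}\frac{\psi(\ell)}\ell=o(1)\qquad(Q\to\infty).
\end{equation}
Take $Q=T'^9$ and $y=(\log Q)^A$. The primes $\ell>y$ dividing $e$ or $e'$ have reciprocal sum $o(1)$.

For $\Theta$ we need only consider the integer case. Let $\psi$ be the primitive character inducing $\chi\chi'$. For fixed $\ba$, distinct $\ba'$ give distinct $\psi$, so \eqref{eq:short} fails for only $O(T')$ vectors $\ba'$. For these the trivial bound $L(1,\psi)\ll\log T'$ gives $\Theta\ll(\log T')^{O(1)}$, and their contribution is $o(1)$. For the other pairs we may truncate the sum defining $\Theta$ at $y$. Hasse's bound for curves of genus one shows that $\bigl(\frac{\Delta(\ba)}\ell\bigr)$ has $\pi_\ell$-mean $O^*(\ell^{-1/2})$, and the same then holds for $h(\ell)$. The claim follows from Lemma \ref{lem:exp} with $\xi_\ell=2h(\ell)h'(\ell)$.

The bound for $\Lambda$ is proved in the same way with $T'=T$. We take $\xi_\ell=\chi(\ell)$ in the prime case, and $\xi_\ell=4\cdot\mathbf 1_{\ell\mid\Delta(\ba)R(\ba)}$ in the integer case.
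\end{proof}

\section{Summing over the fibres}\label{sec:sum}

\subsection{The second moment}

\begin{proposition}\label{prop:main}
Suppose that marked forms are attached to the sets $\cT^*(T)$ as in \eqref{eq:attached}, and let $r_\ba$ denote their representation functions. Then the set of $n$ with $r_\ba(n)>0$ for some $\ba$ has lower density at least $1-O^*(z^{-1/2})$ relative to $\{n\in\cA:n\equiv n_0\bmod N\}$.
\end{proposition}

\begin{proof}
Let $T_j=\lambda^j$, where $\lambda\geq3$ is so large that the sets $D(\cT^*(T_j))$ are disjoint. Fix a large $J$, and let $j$ run over $j_0\leq j\leq Jj_0$. In the prime case $j_0$ is a constant, large in terms of all the preceding choices. In the integer case $j_0=\lceil\log\log X\rceil$. Let $\beta_j$ be proportional to $1/j$ with $\sum_j\beta_j=1$, so that $\beta_j\ll1/(j\log J)$. Define
\[
Z(n)=\sum_j\frac{\beta_j}{\#\cT^*(T_j)}\sum_{\ba\in\cT^*(T_j)}\frac{r_\ba(n)}{\av{r_\ba}}.
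\]
Then $\av Z=1$. We expand $\av{Z^2}$ as a sum over pairs $(\ba,\ba')$.

By Lemmas \ref{lem:diagonal} and \ref{lem:euler}, and since $\#\cT^*(T_j)\gg T_j^2/j$, the terms with $\ba=\ba'$ contribute
\[
\ll\sum_j\beta_j^2\,j\ll\frac1{\log J}.
\]
In all other terms $D(\ba)\neq D(\ba')$, so Proposition \ref{prop:correlation} applies. For each pair of scales we separate the divisor function from $\Theta$ by Cauchy--Schwarz, and use Lemmas \ref{lem:family} and \ref{lem:euler}. These terms contribute at most $\varphi(N)(1+O^*(z^{-1/2}))$ once $j_0$ and $X$ are large. Taking $J$ large enough, we obtain
\[
\av{Z^2}\leq\varphi(N)\bigl(1+O^*(z^{-1/2})\bigr)
\]
for all large $X$. Another application of Cauchy--Schwarz gives
\[
\av{\mathbf 1_{Z>0}}\geq\frac{\av Z^2}{\av{Z^2}}\geq\frac{1-O^*(z^{-1/2})}{\varphi(N)}.
\]
The function $Z$ is supported on the class $n_0\bmod N$, which has density $1/\varphi(N)$ in $\cA$.
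\end{proof}

\subsection{Proof of Theorem \ref{thm:biquadratic}}
Theorem \ref{thm:biquadratic} is the case $\cU_\ell=\Z_\ell^4$ of the following result.

\begin{theorem}\label{thm:precise}
Let $F$ be a smooth form of bidegree $(2,2)$ over $\Q$, and let $V\subset\PP^1(\R)^2$ be a non-empty open set on which $F>0$. Let $R\in\Z[s,t]$ be a non-zero form. For each prime $\ell$ let $\cU_\ell\subset\Z_\ell^4$ be compact and open. Assume that, for all large $\ell$, the set $\cU_\ell$ contains every $(\ba,\bu)$ with $F(\ba;\bu)\not\equiv0$ or $R(\ba)\bu\not\equiv\mathbf0$ modulo $\ell$.

Call $n\geq1$ admissible if $n\in F(\cU_\ell)$ for every $\ell$. Then almost all admissible integers, and almost all admissible primes, are values of $F$ at a point of $\Z^4$ which lies above $V$ and in every $\cU_\ell$.
\end{theorem}

\begin{proof}
Let $\Delta$ be the discriminant of $F$ with respect to $\bu$, and let $z$ be large. Fix a positive integer $n_1$ composed of primes $\ell\leq z$. In the prime case take $n_1=1$. The set
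\[
\mathcal E=\Bigl\{n\in\Z_M^\times:n_1n\in F\Bigl(\prod_{\ell\leq z}\cU_\ell\Bigr)\Bigr\}
\]
is compact. Write $q_\ba=F(\ba;\cdot)/n_1$.

Given $n_0\in\mathcal E$, choose $(\ba_\ell,\bu_\ell)\in\cU_\ell$ with $q_{\ba_\ell}(\bu_\ell)=n_0$ for each $\ell\leq z$. After moving $\ba_\ell$ slightly and rescaling $\bu_\ell$, we may assume that $\Delta(\ba_\ell)\neq0$. The gradient of $q_{\ba_\ell}$ at $\bu_\ell$ is non-zero; let $v_\ell$ be its valuation. By Hensel's lemma, for all large $k$ the form $q_{\ba_\ell}$ maps the uniform distribution on $\bu_\ell+\ell^k\Z_\ell^2$ to that on $n_0+\ell^{k+v_\ell}\Z_\ell$. The same is true of $q_\ba$ when $\ba$ is close enough to $\ba_\ell$. Every smaller ball in the image arises in the same way from a smaller ball in the source.

By compactness, $\mathcal E$ is thus a disjoint union of classes $n_0\bmod N$, to a common modulus $N$, with the following property. For each of them there are residue classes $\ba_0\bmod M^k$ and $\Omega$, whose product lies in $\prod_{\ell\leq z}\cU_\ell$, such that Definition \ref{def:marked}(2) holds for $q_\ba$ whenever $\ba\equiv\ba_0\bmod M^k$. We may also assume that each $|\Delta|_\ell$ with $\ell\leq z$ is constant on the class of $\ba_0$.

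Choose a box $\cB$ as in \S\ref{sec:fibres} and a weight $w$ such that $\cB\times\operatorname{supp}w$ lies above $V$. We then have marked forms $(q_\ba,\Omega,w,e)$ attached to parameter sets of type (I). By Proposition \ref{prop:main}, all but a proportion $O^*(z^{-1/2})$ of the $n\in\cA\cap\mathcal E$ satisfy $r_\ba(n)>0$ for some $\ba$. For such $n$ we get a solution of $F(\ba;\bu)=n_1n$ which lies above $V$ and in $\cU_\ell$ for $\ell\leq z$. Let $\ell>z$. If $\ell\nmid n$ then $F(\ba;\bu)$ is a unit at $\ell$. If $\ell\mid n$ then $\ell\nmid R(\ba)$, and $\bu\not\equiv\mathbf0\bmod\ell$ because $n$ is squarefree. In both cases $(\ba,\bu)\in\cU_\ell$.

In the integer case the sets $n_1\cA$ are disjoint, and finitely many of them cover a set of density $1-O^*(1/z)$. So in both cases the exceptions have upper density $O^*(z^{-1/2})$. Letting $z\to\infty$ completes the proof.
\end{proof}

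\section{Cubic surfaces}\label{sec:cubic}

\subsection{Proof of Theorem \ref{thm:cubic}}
Write $\Q^4$ as the direct sum of the planes corresponding to the two lines. In these coordinates $C=P(\ba;\bu)+Q(\ba;\bu)$, where $P$ and $Q$ have bidegrees $(2,1)$ and $(1,2)$. The map
\[
\Phi(\ba;\bu)=\bigl(Q(\ba;\bu)\ba,\ -P(\ba;\bu)\bu\bigr)
\]
has bidegree $(2,2)$ and satisfies $C\circ\Phi=0$. It is the classical parametrisation that identifies $Y$ with the blow-up of $\PP^1\times\PP^1$ along the \'etale scheme $\Sigma=\{P=Q=0\}$ of degree $5$. We now return to the original coordinates, and let $F$ be the $x_0$-coordinate of $\Phi$. The smooth curve $x_0=0$ meets each exceptional line once, so $F$ is smooth. Let $R$ be a non-zero integral multiple of the resultant of $P$ and $Q$ with respect to $\bu$.

For $g\in\Q^\times$, let $\cU_\ell(g)$ be the set of points of $\Z_\ell^4$ at which $g^{-1}\Phi$ is a primitive vector of $\Z_\ell^4$ congruent to $\mathbf b$ modulo $m$. These sets satisfy the hypotheses of Theorem \ref{thm:precise} for the form $g^{-1}F$. Our task is to choose $g$ so that the local solutions of \eqref{eq:cubic} lift.

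Let $S$ be a finite set of primes which contains those dividing $m$. We take it so large that, for $\ell\notin S$, the whole configuration has good reduction, the form $F$ takes every non-zero value modulo $\ell$, and the curve $F=0$ has an $\mathbb F_\ell$-point outside $\Sigma$. Apart from a set of arbitrarily small density, we may restrict to $n$ with bounded valuations at the primes of $S$. The locally soluble values then form a compact subset $\mathcal E$ of $\prod_{\ell\in S}(\Z_\ell\smallsetminus\{0\})$.

Fix a point of $\mathcal E$ and corresponding primitive solutions $\bx_\ell$ for $\ell\in S$. Fix also a real solution $\bx_\infty$ above $V$ with positive $x_0$-coordinate. We may move these off the exceptional lines without changing their $x_0$-coordinates. Then $\Phi(\ba_v;\bu_v)=c_v\bx_v$ for some $c_v\in\Q_v^\times$ and some $(\ba_v,\bu_v)\in\Q_v^4$, for each $v\in S\cup\{\infty\}$.

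The scheme $\Sigma$ has a closed point of odd degree; let $E$ be its residue field. By Dirichlet's theorem for $E$, there is $\alpha\in E^\times$ which is close to $c_\ell$ above each $\ell\in S$, has the sign of $c_\infty$ at every real place, and generates a prime ideal of degree one away from $S$. Let $\ell_0$ be the norm of this ideal, and put $g=\Nm_{E/\Q}\alpha$. Since $[E:\Q]$ is odd, $g/c_v$ is a square for all $v\in S\cup\{\infty\}$. Rescaling $\bu_v$, we may assume that $c_v=g$. After multiplying $g$ by a square composed of primes in $S$ and rescaling again, we have $(\ba_\ell,\bu_\ell)\in\cU_\ell(g)$ for $\ell\in S$. Multiplying $\bu_\ell$ by units close to $1$ shows that $\prod_{\ell\in S}g^{-1}F(\cU_\ell(g))$ is a neighbourhood of our point of $\mathcal E$. Also $g^{-1}F>0$ near $(\ba_\infty,\bu_\infty)$.

We claim that $g^{-1}F(\cU_\ell(g))=\Z_\ell$ for all $\ell\notin S$. For $\ell\neq\ell_0$ this follows from the choice of $S$ and Hensel's lemma. For $\ell=\ell_0$ the scheme $\Sigma$ has a $\Z_\ell$-point, represented by a pair $\mathbf p$ of primitive vectors. For $\mathbf h\in\Z_\ell^4$ we have
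\[
\ell^{-1}\Phi(\mathbf p+\ell\mathbf h)\equiv d\Phi_{\mathbf p}(\mathbf h)\bmod\ell.
\]
The image of this linear map modulo $\ell$ is the plane corresponding to the exceptional line above $\mathbf p$, and $x_0$ does not vanish identically on it. So every residue is the $x_0$-coordinate of a non-zero vector in the image. As $\ell$ divides $g$ exactly once, Hensel's lemma proves the claim.

By compactness, finitely many values of $g$ account for all of $\mathcal E$. For each of them we apply Theorem \ref{thm:precise} to $g^{-1}F$, and take $\bx=g^{-1}\Phi(\ba;\bu)$. \qed

\subsection{Proof of Theorem \ref{thm:fermat}}
Here the conic bundle has no section, and we use parameter sets of type (II). The parametrisation below is a form of Euler's solution (see \cite[\S13.7]{HW08}). Given $\ba=(s,t)$, put
\begin{equation}\label{eq:euler}
3(x_0,x_1,x_2,x_3)=(s^2y_0+ty_1,\ -t^2y_0-sy_2,\ t^2y_0+sy_1,\ s^2y_0+ty_2).
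\end{equation}
Expanding gives
\begin{equation}\label{eq:identity}
27(x_1^3+x_2^3+x_3^3-x_0^3)=(s^3-t^3)(y_1-y_2)(y_1^2+y_1y_2+y_2^2-3st\,y_0^2).
\end{equation}
Let $\rho=e^{2\pi i/3}$, and let $\alpha$ be a complex number of norm $st$. The last factor in \eqref{eq:identity} vanishes at
\[
y_0=\Nm\gamma,\qquad y_1=\Tr(\rho\alpha\gamma^2),\qquad y_2=\Tr(\rho^2\alpha\gamma^2).
\]
Write $\bx(\gamma)$ for the resulting vector.

For $s,t\in\mathcal N$ we choose $\alpha\in\Z[\rho]$ of norm $st$ with $\alpha\equiv1\bmod\sqrt{-3}$. For $\gamma\in\Z[\rho]\cong\Z^2$ we then have $y_1\equiv y_2\equiv-y_0\bmod3$, so $\bx(\gamma)$ is integral. The binary quadratic form $x_0(\gamma)$ has coefficients $O(|\ba|^2)$ and discriminant
\[
\Delta(s,t)=\tfrac13s(4t^3-s^3).
\]
This quartic is separable and reducible. We take $R=st(s^3-t^3)$, and impose $\ba\equiv(1,1)\bmod M^3$, so that $\Delta(\ba)\in\Z_M^\times$.

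We first choose the real data. On the real surface, $x_1+x_2$ and $x_0-x_3$ have the same sign. So a general point of $V$ lies in a plane $t(x_1+x_2)=s(x_0-x_3)$ with $s,t>0$ and $\Delta R\neq0$. This plane is parametrised by \eqref{eq:euler}, and the point lies on the conic in \eqref{eq:identity}. It is therefore a real multiple of $\bx(\gamma)$ for a suitable argument of $\alpha\gamma^2$. Let $\epsilon$ be the sign of $x_0(\gamma)$ there. Let $\cB$ be a small box about $(s,t)$, and let $w(\gamma)$ be a fixed smooth function of $\arg(\alpha\gamma^2)$ with small support about that argument. Then, on the support of $w$, the vector $\bx(\gamma)$ represents a point of $V$ and $\epsilon x_0(\gamma)\gg T^2\Nm\gamma$.

We next choose $\Omega$. Let $n_1$ be composed of primes $\ell\leq z$, let $N=M$, and let $n_0\in\Z_M^\times$ be arbitrary. There is a square root $\sqrt{st}\equiv1\bmod M^2$ in $\Z_M$. The unit $\alpha/\sqrt{st}$ has norm $1$ and is congruent to $1$ modulo $\sqrt{-3}$, so it equals $\theta/\bar\theta$ for a unit $\theta$ of $\Z[\rho]\otimes\Z_M$. Writing $\theta\gamma=u+v\rho$, we find that
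\[
\bx(\gamma)\equiv(\Nm\theta)^{-1}\,v\,(v-u,\ -u,\ v-u,\ u)\bmod M.
\]
When $v=1$, this vector is primitive at every $\ell\leq z$, and $\partial x_0/\partial u$ is a unit. By Hensel's lemma there is $\gamma_0$ with $v=1$ and $\epsilon x_0(\gamma_0)=n_1n_0$. Let $\Omega$ be the class of $\gamma_0$ modulo $n_1M$. Then $q=\epsilon x_0/n_1$ satisfies Definition \ref{def:marked}(2), and we have marked forms as in \eqref{eq:attached}.

By Proposition \ref{prop:main}, applied to each class $n_0\bmod M$, all but a proportion $O^*(z^{-1/2})$ of the $n\in\cA$ satisfy $n_1n=\epsilon x_0(\gamma)$ for some $\ba$ and some $\gamma\in\Z[\rho]\cap\Omega$ with $w(\gamma)>0$ and $\gcd(n,R(\ba))=1$. It remains to check that $\bx(\gamma)$ is primitive at the primes $\ell>z$. If $\ell$ divides every coordinate, then $\ell\mid n$, and so $\ell\nmid st(s^3-t^3)$. By \eqref{eq:euler} it then divides $y_0,y_1,y_2$, hence $\alpha\gamma^2$, and hence $\gamma$. This gives $\ell^2\mid n$, which is impossible.

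Thus $\epsilon\bx(\gamma)$ is a solution of the required kind with denominator $n_1n$. We conclude as in the proof of Theorem \ref{thm:precise}, by summing over $n_1$ and letting $z\to\infty$. \qed

\begin{thebibliography}{SSD98}

\bibitem[BF11]{BF11} J. Bourgain and E. Fuchs, \emph{A proof of the positive density conjecture for integer Apollonian circle packings}, J. Amer. Math. Soc. \textbf{24} (2011), 945--967.

\bibitem[BW24]{BW} T. Browning and F. Wilsch, \emph{Integral points on cubic surfaces: heuristics and numerics}, arXiv:2407.16315.

\bibitem[FLS18]{FLS18} C. Frei, D. Loughran and E. Sofos, \emph{Rational points of bounded height on general conic bundle surfaces}, Proc. Lond. Math. Soc. \textbf{117} (2018), 407--440.

\bibitem[GS22]{GS22} A. Ghosh and P. Sarnak, \emph{Integral points on Markoff type cubic surfaces}, Invent. Math. \textbf{229} (2022), 689--749.

\bibitem[GrS03]{GrS03} A. Granville and K. Soundararajan, \emph{The distribution of values of $L(1,\chi_d)$}, Geom. Funct. Anal. \textbf{13} (2003), 992--1028.

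\bibitem[HR74]{HR74} H. Halberstam and H.-E. Richert, \emph{Sieve methods}, Academic Press, 1974.

\bibitem[HW08]{HW08} G. H. Hardy and E. M. Wright, \emph{An introduction to the theory of numbers}, 6th ed., Oxford University Press, 2008.

\bibitem[HB02]{HB02} D. R. Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. \textbf{155} (2002), 553--595.

\bibitem[IK04]{IK04} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, American Mathematical Society, 2004.

\bibitem[Lan94]{Lan94} S. Lang, \emph{Algebraic number theory}, 2nd ed., Springer, 1994.

\bibitem[SSD98]{SSD98} J. B. Slater and P. Swinnerton-Dyer, \emph{Counting points on cubic surfaces, I}, Ast\'erisque \textbf{251} (1998), 1--12.

\bibitem[Ten15]{Ten15} G. Tenenbaum, \emph{Introduction to analytic and probabilistic number theory}, 3rd ed., American Mathematical Society, 2015.

\bibitem[Wan21]{Wan21} V. Y. Wang, \emph{Sums of cubes and the Ratios Conjectures}, arXiv:2108.03398.

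\bibitem[Wan23]{Wan23} V. Y. Wang, \emph{Prime Hasse principles via Diophantine second moments}, arXiv:2304.08674.

\end{thebibliography}

\end{document}
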